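# The Hardt–Simon foliation and the Simon–Solomon theorem for the Allen–Cahn equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every even dimension $n\ge 8$ we construct a continuous, strictly ordered family of global minimizers of the Allen–Cahn energy that contains the saddle-shaped solution and whose graphs foliate $\mathbb R^n\times(-1,1)$. We then prove that every bounded entire solution with the Simons cone as a multiplicity-one blow-down belongs to this family, up to translation and sign. No symmetry, stability, minimality or rate of convergence is assumed. The main new tool is a Hardy inequality for the odd and even parts of a solution.

## 1. Introduction

Throughout, $m\ge4$, $n=2m$, $k=m-1$ and $f(u)=u-u^3$. Unless a domain is specified, a *solution* is a bounded entire solution of
$$\Delta u+f(u)=0\quad\text{in }\mathbb R^n .$$
Its nodal set is $\Gamma_u=\{u=0\}$. For $x=(x',x'')\in\mathbb R^m\times\mathbb R^m$ put
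$$s=|x'|,\qquad t=|x''|,\qquad y=\frac{s+t}{\sqrt2},\qquad z=\frac{s-t}{\sqrt2}.$$
The Simons cone is $\mathcal C=\{z=0\}$, with unit normal $\nu=\nabla z$. A function is *invariant* if it depends only on $(s,t)$. We write $H(\tau)=\tanh(\tau/\sqrt2)$. Let $\alpha<\beta$ be the roots of $\gamma^2-(n-3)\gamma+(n-2)=0$, so that $1<\alpha\le2$.

### Known results

The cone $\mathcal C$ is the singular leaf of a foliation of $\mathbb R^n$ by area-minimizing hypersurfaces [BDG, HS]. By Simon–Solomon [SS] and Mazet [Ma], every minimal hypersurface asymptotic to $\mathcal C$ is a translate of a leaf. For the Allen–Cahn equation the following was known.

- Cabré and Terra [CT1] constructed the saddle-shaped solution $U_0$, which is invariant, odd in $z$, and has the sign of $z$. Cabré [Ca] proved its uniqueness, and its stability for $n\ge14$. Stability for $n=8,10,12$ is treated in [LWW2].
- Pacard and Wei [PW] constructed stable solutions near very large dilations of the smooth leaves. Using them as barriers, Liu, Wang and Wei [LWW1] constructed, for each $a\in\mathbb R$, a global minimizer with nodal set $t=s+as^{-\alpha}+o(s^{-\alpha})$.
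- S. Lee and T. Lee [LL] proved that inclusion of the positive phases orders two solutions asymptotic to the cone. They asked whether the nodal sets of these solutions foliate $\mathbb R^n$, and whether such a family exhausts all solutions asymptotic to $\mathcal C$.
- Lee and Sarnataro [LS] proved that $U_0$ is a global minimizer, and the only one with $a=0$. They also proved symmetry and ordering for global minimizers with the above expansion. They formulate the existence of a continuous foliation as a problem, and identify the exclusion of jumps at every parameter as its main difficulty.

### New results

**Theorem A (foliation).** There are invariant solutions $U_c$, $-1<c<1$, with $U_c(0)=c$ and $U_{-c}(s,t)=-U_c(t,s)$, where $U_0$ is the saddle-shaped solution, such that:

1. The map $c\mapsto U_c$ is continuous into $C^2_{\rm loc}$ and pointwise strictly increasing, and $U_c\to\pm1$ locally uniformly as $c\to\pm1$.
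2. Each $U_c$ is a global minimizer. It is the only solution with its boundary values in any bounded domain.
3. The nodal sets of the $U_c$ partition $\mathbb R^n$. For $c\ne0$, the nodal set is a smooth hypersurface on one side of $\mathcal C$, diffeomorphic to $S^{m-1}\times\mathbb R^m$.
4. Near infinity, $\Gamma_{U_c}$ is the normal graph of a function $h_c$ over $\mathcal C$, and $h_c-h_{c'}=|x|^{-\alpha+o(1)}$ whenever $c<c'$.

With $\sigma=\int_{\mathbb R}H'^2$, define the rescaled energy measures
$$\mu_{u,R}(E)=\frac{1}{\sigma R^{n-1}}\int_{RE}\Big(\frac12|\nabla u|^2+\frac14(1-u^2)^2\Big).$$
Their limits along sequences $R\to\infty$ are the *blow-downs* of $u$.

**Theorem B (classification).** Let $u$ be a solution such that $\mu_{u,R_j}\rightharpoonup\mathcal H^{n-1}\llcorner\mathcal C$ for one sequence $R_j\to\infty$. Then
$$u=\pm U_c(\cdot-x_0)\qquad\text{for some }c\in(-1,1),\ x_0\in\mathbb R^n .$$
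In particular, $u$ is a global minimizer and is $O(m)\times O(m)$-invariant about $x_0$.

By facts (F2) and (F3) below, the hypothesis holds in two natural situations:

- $\Gamma_u$ is asymptotic to $\mathcal C$ in the $C^1$ sense of [LL];
- $u$ is a global minimizer and $u(R_j\,\cdot)\to\pm\operatorname{sgn}z$ in $L^1_{\rm loc}$.

Thus the two theorems answer both questions of [LL] and solve the foliation problem of [LS]. The proofs do not use the results of [PW, LWW1, LWW2, LS], so they also give a new proof that $U_0$ is minimizing. The range $n\ge8$ in Theorem A is sharp, since $U_0$ is unstable in lower dimensions (see [CT1, CT2]). Our argument uses the reflection $s\leftrightarrow t$ and does not cover the other Lawson cones.

### Method

We split a solution into its odd and even parts in $z$. This splitting, and the monotonicity conditions that we impose on the two parts, come from [LS], where they are used at the single parameter $a=0$. The new point (Section 2) is that these conditions force *every* solution satisfying them to be strictly stable. Strict stability excludes jumps and gives the foliation (Section 3). It also forces distinct leaves to separate at the slow rate $|x|^{-\alpha}$ (Section 5). Together with an asymptotic analysis in the style of [AA, SS] and a nodal comparison principle as in [LL], this yields Theorem B.

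### Quoted facts

**(F1)** [Mo1, Mo2] If $u$ is a nonconstant solution, then $|u|<1$, the function $H^{-1}(u)$ is $1$-Lipschitz, and $\mu_{u,R}(B_1)$ is nondecreasing in $R$.

**(F2)** Standard barriers and gradient estimates give $1-|u|+|\nabla u|\le Ce^{-\operatorname{dist}(\cdot,\Gamma_u)}$. In particular $u\equiv\pm1$ if $\Gamma_u=\emptyset$. The only bounded positive solution in a half-space with zero boundary values is $H$ of the distance to the boundary [An].

**(F3)** [HT] Let $u_j$ be solutions and $R_j\to\infty$. Any limit of locally bounded measures $\mu_{u_j,R_j}$ is the weight of a stationary integral varifold. For global minimizers the measures are locally bounded and the limit is the perimeter measure of the limiting phase. Suppose the limit is $\mathcal H^{n-1}\llcorner\mathcal C$. By Wang's Allard-type theorem [Wa, Theorem 9.1], on compact subsets of $\mathbb R^n\setminus\{0\}$ the sets $R_j^{-1}\Gamma_{u_j}$ are then eventually single normal graphs over $\mathcal C$, tending to $\mathcal C$ in $C^1$, across which $u_j$ changes sign. If $u_j$ is positive on the side $z>0$, we say that *$u_j\to\mathcal C$ at scale $R_j$*.

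**(F4)** [Ca] We have $\partial_yU_0\ge0$ and $\partial_zU_0\ge0$ in $\{z>0\}$.

## 2. A Hardy inequality and strict stability

Let $\Omega=\{0<z<y\}\subset\mathbb R^n$. Integrals are taken with respect to Lebesgue measure on $\mathbb R^n$. Invariant vector fields are written in the orthonormal frame $(\nabla y,\nabla z)$, so that
$$\operatorname{div}Y=\partial_yY^y+\partial_zY^z+2k\,\frac{yY^y-zY^z}{y^2-z^2}.$$
If $v$ is invariant and $S=-\Delta v$, differentiation gives
$$\Delta v_y=-S_y+k(\sigma_+v_y-\sigma_-v_z),\qquad \Delta v_z=-S_z+k(\sigma_+v_z-\sigma_-v_y),\tag{2.1}$$
where
$$\sigma_+=\frac{2(y^2+z^2)}{(y^2-z^2)^2},\qquad\sigma_-=\frac{4yz}{(y^2-z^2)^2}.$$
In $\Omega$ we have $\sigma_+>\sigma_->0$. Set
$$T=y\,\partial_z+3z\,\partial_y .$$

**Lemma 2.1.** Let $v$ be smooth and invariant on an invariant open set $O\subset\{|z|<y\}$, with $v_z>0$ and $zv_y\ge0$. Put $S=-\Delta v$. Then for all $\psi\in C_c^\infty(O)$,
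$$\int|\nabla\psi|^2\ge\int\Big(\frac13\frac{S_z}{v_z}+\frac23\frac{TS}{Tv}+w_v\Big)\psi^2,\qquad w_v=\frac{6z^2v_z^2}{(y^2-z^2)(Tv)^2}.$$

*Proof.* For any smooth vector field $Y$, expanding $\int|\nabla\psi+\psi Y|^2\ge0$ gives
$$\int|\nabla\psi|^2\ge\int(\operatorname{div}Y-|Y|^2)\psi^2 .$$
Put
$$\lambda=\frac{v_y}{v_z},\qquad q=z\lambda\ge0,\qquad d=y+3q=\frac{Tv}{v_z},\qquad \mathbf t=(1,-\lambda),$$
and choose
$$Y=-\nabla\log v_z+X,\qquad X=-A\nabla\lambda+B\,\mathbf t,\qquad A=\frac{2z}{d},\qquad B=\frac{2(y+q)}{d^2}.$$
Then
$$\operatorname{div}Y-|Y|^2=-\frac{\Delta v_z}{v_z}+\frac{\operatorname{div}(v_z^2X)}{v_z^2}-|X|^2 .$$
By (2.1),
$$\frac{\operatorname{div}(v_z^2\nabla\lambda)}{v_z^2}=-\frac{S_y-\lambda S_z}{v_z}-k\sigma_-(1-\lambda^2).$$
The identity $v_{yz}=v_{zy}$ reads $\mathbf t\cdot\nabla\log v_z=\partial_z\lambda$. Hence
$$\frac{\operatorname{div}(v_z^2\mathbf t)}{v_z^2}=\partial_z\lambda+\frac{2k(y+q)}{y^2-z^2}.$$

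Regard $A$ and $B$ as functions of three independent variables $(y,z,\lambda)$, with subscripts denoting partial derivatives. Combining the last three formulas gives
$$\operatorname{div}Y-|Y|^2=\frac{(1-A\lambda)S_z+AS_y}{v_z}+K|\nabla\lambda|^2+\mathbf c\cdot\nabla\lambda+M_0+kM_1,\tag{2.2}$$
where
$$\begin{aligned}
K&=-A_\lambda-A^2,\\
\mathbf c&=(-A_y,\;B-A_z)+(B_\lambda+2AB)\,\mathbf t,\\
M_0&=B_y-\lambda B_z-B^2(1+\lambda^2),\\
M_1&=-\sigma_++\sigma_-\big(\lambda+(1-\lambda^2)A\big)+\frac{2B(y+q)}{y^2-z^2}.
\end{aligned}$$
The first term on the right of (2.2) equals $\frac13S_z/v_z+\frac23TS/Tv$. For the others we compute
$$A_y=-\frac{2z}{d^2},\qquad A_z=\frac{2y}{d^2},\qquad A_\lambda=-\frac{6z^2}{d^2},$$
$$B_y=\frac{2(q-y)}{d^3},\qquad B_z=-\frac{\lambda(10y+6q)}{d^3},\qquad B_\lambda+2AB=\frac{2z(q-y)}{d^3}.$$
Thus $K=2z^2/d^2$ and $\mathbf c=4z\lambda d^{-3}(2z,\,y+q)$. Completing the square,
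$$K|\nabla\lambda|^2+\mathbf c\cdot\nabla\lambda+M_0=\frac2{d^2}\Big|z\nabla\lambda+\frac\lambda d(2z,\,y+q)\Big|^2+\frac{4\lambda^2(y^2+6yq+3q^2)-6(y+q)^2}{d^4}.$$
Since $y+q\le d$, this is at least $-6/d^2$. Also
$$M_1=\frac{4z^2(y-q)^2}{y\,d\,(y^2-z^2)^2}+\frac{2(y^3+yq^2+6q^3)}{y\,d^2(y^2-z^2)}\ge\frac{2y^2}{d^2(y^2-z^2)}.$$
Because $k\ge3$, the last four terms of (2.2) add up to at least
$$\frac{6y^2}{d^2(y^2-z^2)}-\frac6{d^2}=w_v.\qquad\square$$

For an invariant function $u$, write $u=u_1+u_2$ with $u_1$ odd and $u_2$ even in $z$. Let $D$ be $\mathbb R^n$ or a ball centred at $0$. We call $u$ *admissible in $D$* if
$$u_1\ge0\ge u_2,\qquad \partial_yu_i\ge0,\qquad\partial_zu_i\ge0\quad(i=1,2)\qquad\text{in }\Omega\cap D .$$

For a constant $\varepsilon$, the odd and even parts of $f(u)-\varepsilon$ are
$$S_1=u_1(1-u_1^2-3u_2^2),\qquad S_2=u_2(1-u_2^2-3u_1^2)-\varepsilon .$$
With $a=1-3u_1^2-3u_2^2$ and $b=-6u_1u_2$, we have $f'(u)=a+b$ and
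$$\nabla S_1=a\nabla u_1+b\nabla u_2,\qquad\nabla S_2=a\nabla u_2+b\nabla u_1.\tag{2.3}$$
If $u$ is admissible, then $b\ge0$ in $\Omega\cap D$.

**Proposition 2.2.** Let $u$ be an admissible solution of $\Delta u+f(u)=\varepsilon$ in $D$, with $u_1\not\equiv0$. There is a continuous function $w>0$ on $\Omega\cap D$ such that
$$Q_u(\varphi):=\int_D|\nabla\varphi|^2-f'(u)\varphi^2\ \ge\int_{\Omega\cap D}w\,(\varphi_1^2+\varphi_2^2)$$
for every invariant $\varphi\in H^1_0(D)$.

*Proof.* The function $\partial_zu_1$ is even and nonnegative in $O=\{|z|<y\}\cap D$. By (2.1), (2.3) and parity,
$$(\Delta+a-k\sigma_+)\partial_zu_1=-b\,\partial_zu_2-k\sigma_-\partial_yu_1\le0\quad\text{in }O.$$
The strong maximum principle gives $\partial_zu_1>0$ in $O$, and so $u_1>0$ in $\Omega\cap D$. The same equation with the indices exchanged shows that, in $\Omega\cap D$, either $\partial_zu_2>0$ or $\partial_zu_2\equiv0$. In the second case it forces $b\equiv0$, that is, $u_2\equiv0$.

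By parity,
$$\tfrac12Q_u(\varphi)=\int_{\Omega\cap D}|\nabla\varphi_1|^2+|\nabla\varphi_2|^2-a(\varphi_1^2+\varphi_2^2)-2b\,\varphi_1\varphi_2 .$$
The axes $\{st=0\}$ have zero capacity, and $\varphi_1$ has zero trace on $\mathcal C$. By density and Fatou's lemma we may therefore assume that $\varphi_2\in C_c^\infty(O)$ and $\varphi_1|_\Omega\in C_c^\infty(\Omega\cap D)$.

Suppose first that $u_2\not\equiv0$. Apply Lemma 2.1 to $(v,\psi)=(u_1,\varphi_2)$ on $O$. All integrands are even, so the inequality holds on $\Omega\cap D$. Apply it also to $(v,\psi)=(u_2,\varphi_1)$ on $\Omega\cap D$. Put
$$\vartheta=\Big(\frac{\partial_zu_2}{\partial_zu_1}\Big)^{1/3}\Big(\frac{Tu_2}{Tu_1}\Big)^{2/3}>0 .$$
By (2.3) and the arithmetic–geometric mean inequality, with integrals over $\Omega\cap D$,
$$\int|\nabla\varphi_2|^2\ge\int(a+b\vartheta+w_{u_1})\varphi_2^2,\qquad\int|\nabla\varphi_1|^2\ge\int(a+b\vartheta^{-1}+w_{u_2})\varphi_1^2 .$$
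Since $\vartheta\varphi_2^2+\vartheta^{-1}\varphi_1^2\ge2\varphi_1\varphi_2$, the claim follows with $w=\min(w_{u_1},w_{u_2})$.

If $u_2\equiv0$, then $b=0$ and we use $v=u_1$ for both $\varphi_1$ and $\varphi_2$. $\square$

## 3. The foliation

For $R>0$ and $0\le\varepsilon\le1$, consider
$$\Delta u+f(u)=\varepsilon\ \text{ in }B_R,\qquad u=U_0\ \text{ on }\partial B_R.\tag{3.1}$$
The constant $-2$ is a subsolution and $U_0$ is a supersolution. Fix $\Lambda=27$ and iterate
$$(\Lambda-\Delta)u^{j+1}=\Lambda u^j+f(u^j)-\varepsilon,\qquad u^{j+1}|_{\partial B_R}=U_0,\qquad u^0=U_0 .$$
The iterates are invariant and smooth on $\overline B_R$. They decrease, with convergence in $C^1$, to a solution $u_{\varepsilon,R}\ge-2$ of (3.1). This solution lies above every subsolution with values between $-3$ and $U_0$. In particular it is nonincreasing in $\varepsilon$, and $u_{0,R}=U_0$.

**Lemma 3.1.** The solution $u_{\varepsilon,R}$ is admissible in $B_R$.

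*Proof.* We show by induction that $u^j$ is admissible and that $u^j_1\le U_0$ in $\{z>0\}$. For $j=0$ this is (F4).

Let $G=\Lambda u^j+f(u^j)-\varepsilon$. The induction hypothesis, (2.3) and the choice of $\Lambda$ show that $G$ is admissible, and that $G_1\le\Lambda U_0+f(U_0)$ in $\{z>0\}$. The maximum principle, applied in $B_R\cap\{z>0\}$ and in $B_R$ respectively, gives
$$0\le u_1^{j+1}\le U_0\ \text{ in }\{z>0\},\qquad u_2^{j+1}\le0 .$$

Let $v=u_i^{j+1}$, where $i=1$ or $2$. On $\partial B_R\cap\overline\Omega$, these bounds show that $\nabla(u_1^{j+1}-U_0)$ and $\nabla u_2^{j+1}$ are nonnegative multiples of $(y,z)$. By (F4), $v_y,v_z\ge0$ there.

Suppose that $\min(v_y,v_z)$ has a negative minimum over $\overline{\Omega\cap B_R}$, attained at $p$. Then $p\notin\partial B_R$, and $p\neq0$ because $\nabla v(0)=0$.

If $t(p)>0$, let $\eta$ be the derivative attaining the minimum and let $\tilde\eta$ be the other one. If $p\in\mathcal C$, then $\eta$ is the one that is even in $z$, since the odd one vanishes there. So in all cases $\eta$ has an interior negative local minimum at $p$, and $(\Lambda-\Delta)\eta(p)<0$. But (2.1) gives
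$$(\Lambda-\Delta)\eta\ge k(\sigma_-\tilde\eta-\sigma_+\eta)\ge-k(\sigma_+-\sigma_-)\eta>0\quad\text{at }p,$$
a contradiction.

If $t(p)=0$, then $v_y(p)=v_z(p)$. Hence $v_s=(v_y+v_z)/\sqrt2$, which is smooth near $p$ in $\mathbb R^n$, has a negative local minimum at $p$. This contradicts $(\Lambda+ks^{-2}-\Delta)v_s=\partial_sG_i\ge0$. $\square$

**Lemma 3.2.** The map $\varepsilon\mapsto u_{\varepsilon,R}$ is continuous.

*Proof.* As $\varepsilon'\uparrow\varepsilon$, the functions $u_{\varepsilon',R}$ decrease to a solution of (3.1) lying between $u=u_{\varepsilon,R}$ and $U_0$. By maximality it equals $u$.

The first Dirichlet eigenfunction of $-\Delta-f'(u)$ in $B_R$ is invariant. By Lemma 3.1 and Proposition 2.2, its eigenvalue is positive. So there is $\varphi>0$ with $\Delta\varphi+f'(u)\varphi=-1$ in $B_R$ and $\varphi=0$ on $\partial B_R$. For small $\delta>0$,
$$\Delta(u-\delta\varphi)+f(u-\delta\varphi)=\varepsilon+\delta+O(\delta^2).$$
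Hence $u-\delta\varphi\le u_{\varepsilon',R}\le u$ for $\varepsilon\le\varepsilon'\le\varepsilon+\delta/2$. $\square$

**Lemma 3.3.** For each fixed $\varepsilon>0$, $\limsup_{R\to\infty}u_{\varepsilon,R}(0)\le-1$.

*Proof.* Fix $0<\delta<\varepsilon/2$. Let $\rho=\sqrt{|x|^2+L}$ and $\Psi=H(\rho-L)+\delta$. Since $f'\le1$,
$$\Delta\Psi+f(\Psi)\le\delta+H'(\rho-L)\Delta\rho+f\big(H(\rho-L)\big)L\rho^{-2}.$$
The last two terms tend to $0$ uniformly as $L\to\infty$. Fix $L$ so that $\Delta\Psi+f(\Psi)<\varepsilon$ and $\Psi(0)<-1+2\delta$. We have $\Psi>-1+\delta$ everywhere, and $\Psi>1$ outside some ball $B_{L'}$.

Choose $p$ with $U_0<-1+\delta$ on $B_{L'}(p)$, and let $R>|p|+L'$. Then $u_{\varepsilon,R}<\Psi(\cdot-p)$. Slide the centre from $p$ to $0$ along a segment. A first contact would be interior, which is impossible for a strict supersolution. Thus $u_{\varepsilon,R}(0)<-1+2\delta$. $\square$

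**Proof of Theorem A(1)–(3).** Let $c\in(-1,0)$ be rational. By Lemmas 3.2 and 3.3, for large $R$ there is $\varepsilon(c,R)$ with $u_{\varepsilon(c,R),R}(0)=c$, and $\varepsilon(c,R)\to0$ as $R\to\infty$. For fixed $R$ these solutions are ordered in $c$.

A diagonal sequence $R\to\infty$ gives ordered admissible entire solutions $U_c\le U_0$ with $U_c(0)=c$. Extend the family to all $c\in(-1,0)$ by monotone limits, and to $c>0$ by $U_c(s,t)=-U_{-c}(t,s)$.

By the strong maximum principle, two ordered solutions that agree at a point coincide. This gives the strict ordering. Applied at the origin to monotone limits, it gives continuity in $c$ and the limits $\pm1$. This proves (1).

Let $u$ solve the equation in a bounded domain, with $u=U_c$ on the boundary. Then $\max|u|<1$ by the maximum principle. Sliding $U_{c'}$ from $c'$ near $1$ down to $c$ gives $u\le U_c$, and similarly $u\ge U_c$. Applying this to an energy minimizer proves (2).

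By (F1) and (F3), every blow-down of $U_c$ is a nonzero invariant stationary cone of multiplicity one. The only invariant minimal hypercone is $\mathcal C$. Comparison with $U_0$ fixes the signs, so
$$U_c\to\mathcal C\ \text{ at every sequence of scales }R_j\to\infty.\tag{3.2}$$

By (1), each point lies on exactly one nodal set. Let $c<0$; the case $c>0$ is symmetric. The odd part of $U_c$ is nonzero. Otherwise $U_c<-|U_0|$, and (F2) would give $U_c\equiv-1$. So Proposition 2.2 applies to $U_c$.

Admissibility and the strong maximum principle give $\partial_sU_c>0$ in $\{s>t\}$. Also $U_c<0$ in $\{s\le t\}$, while $U_c(s,t)\to1$ as $s\to\infty$ by (3.2). Hence $\Gamma_{U_c}=\{|x'|=\varrho_c(x'')\}$ for a smooth positive function $\varrho_c$. This proves (3). $\square$

## 4. Linearization at the cone

We show that normalized differences of nodal sets converge to Jacobi fields, that is, to solutions of $\Delta_{\mathcal C}\psi+(n-2)|x|^{-2}\psi=0$ on $\mathcal C\setminus\{0\}$.

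**Lemma 4.1.** Let $u_j\to\mathcal C$ at scale $R_j$, and let $Z_j=H^{-1}(u_j)$. If $x_j/R_j\to p\in\mathcal C\setminus\{0\}$, then $\nabla Z_j(x_j)\to\nu(p)$.

*Proof.* We may argue along subsequences. Let $\ell_j=\operatorname{dist}(x_j,\Gamma_{u_j})=o(R_j)$. If $\ell_j$ is bounded, (F2) and (F3) show that $u_j(x_j+\cdot)$ converges in $C^1_{\rm loc}$ to a translate of $H(\nu(p)\cdot x)$, and we are done.

Suppose $\ell=\ell_j\to\infty$ and, say, $u_j(x_j)>0$. Let $\mathcal G$ be the Green function of $2-\Delta$. The equation gives
$$1-u_j=\mathcal G*F,\qquad F=(1-u_j)^2(2+u_j)\ge0 .$$
By (F2), $F\le Ce^{-2d}$, where $d$ is the distance to $\{u_j\le0\}$. By (F1), $1-u_j(x_j)\ge e^{-\sqrt2\ell}$. The functions $\mathcal G$ and $|\nabla\mathcal G|$ are locally integrable and are $O(e^{-\sqrt2r})$ for $r\ge1$, and $\mathcal G'/\mathcal G\to-\sqrt2$ at infinity.

Fix a small $\delta>0$. The points $\xi$ with
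$$|x_j-\xi|+\sqrt2\,d(\xi)\ge(1+\delta)\ell$$
contribute $o(e^{-\sqrt2\ell})$ to both $\mathcal G*F(x_j)$ and $\nabla\mathcal G*F(x_j)$. Since $|x_j-\xi|+d(\xi)\ge\ell$ always holds, the remaining points satisfy $d(\xi)\le3\delta\ell$ and $|x_j-\xi|\le(1+\delta)\ell$.

By (F3), the sets $\ell^{-1}(\{u_j\le0\}-x_j)$ converge to the half-space $\{\nu(p)\cdot x\le-1\}$. So the remaining points satisfy $|(x_j-\xi)/\ell-\nu(p)|\le C\sqrt\delta$. Letting $j\to\infty$ and then $\delta\to0$ gives $\nabla u_j/(1-u_j)\to\sqrt2\,\nu(p)$ at $x_j$. Finally, $\nabla Z_j=\sqrt2\,\nabla u_j/(1-u_j^2)$. $\square$

**Proposition 4.2.** Let $u_j,\tilde u_j\to\mathcal C$ at scale $R_j$. Let $h_j,\tilde h_j$ be the normal heights of their unscaled nodal sets over $\mathcal C$. Suppose that $N_j\ge R_j^{-n}$ and that
$$\psi_j=N_j^{-1}(h_j-\tilde h_j)(R_j\,\cdot)$$
is locally uniformly bounded on $\mathcal C\setminus\{0\}$. Then a subsequence of $\psi_j$ converges locally uniformly to a Jacobi field. Moreover, for large $j$,
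$$\int_{B_{3R_j}\setminus B_{R_j/2}}|u_j-\tilde u_j|\le CN_jR_j^{n-1}\log R_j.\tag{4.1}$$

*Proof.* We often omit the index $j$. Fix $p\in\mathcal C\setminus\{0\}$. Use Cartesian coordinates $(\xi,x_n)$ centred at $Rp$, with $e_n=\nu(p)$. Put $Q_r=B_r^{n-1}\times(-r,r)$ and $g=H'$. All means over $Q_r$ refer to the measure $g(\tau)^2d\xi\,d\tau$.

*Step 1: an equation with no zeroth-order term.* By Lemma 4.1, $\nabla Z$ and $\nabla\tilde Z$ are as close to $e_n$ as we wish in a ball whose radius is a small multiple of $R$. So the level sets $\{Z=\tau\}$ and $\{\tilde Z=\tau\}$ are graphs $x_n=X(\xi,\tau)$ and $x_n=\tilde X(\xi,\tau)$ for $(\xi,\tau)\in Q_{\rho R}$, with $\rho>0$ small and fixed. In these variables the energy is
$$\int g(\tau)^2\mathcal L(\nabla_\xi X,X_\tau)\,d\xi\,d\tau,\qquad\mathcal L(P,q)=\frac{1+|P|^2}{2q}+\frac q2 .$$
Subtracting the Euler–Lagrange equations, $\zeta=X-\tilde X$ satisfies
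$$\operatorname{div}(g^2\mathbf a\nabla\zeta)=0,\qquad\mathbf a=\int_0^1D^2\mathcal L\big(\nabla\tilde X+\theta\nabla\zeta\big)\,d\theta .\tag{4.2}$$
Since $D^2\mathcal L(0,1)=I$, the matrix $\mathbf a$ is as close to $I$ as we wish. Also $|\zeta|\le CR$ and $|\zeta(\cdot,0)|\le C_0N$.

*Step 2: an $L^2$ bound.* Since $g\asymp e^{-\sqrt2|\tau|}$, integration by parts gives, uniformly in $r$,
$$\int_{-r}^r|\phi-\phi(0)|^2g^2\le C\int_{-r}^r\phi'^2g^2.\tag{4.3}$$
Apply this and the Caccioppoli inequality to the subsolution $\phi=(|\zeta|-C_0N)_+$, which vanishes at $\tau=0$. We get
$$\int_{Q_{r/2}}\phi^2g^2\le Cr^{-2}\int_{Q_r}\phi^2g^2 .$$
Iterate $n+1$ times, use $N\ge R^{-n}$, and decrease $\rho$. Then the mean of $\zeta^2$ over $Q_{\rho R}$ is at most $CN^2$.

On a vertical segment where $|Z|,|\tilde Z|<\rho R$, the layer-cake formula gives
$$\int|u-\tilde u|\,dx_n\le\int_{-\rho R}^{\rho R}|\zeta|\,g\,d\tau .$$
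Integrate in $\xi$. Use Cauchy–Schwarz where $|\tau|\le L\log R$, with $L$ large, and use $|\zeta|\le CR$ elsewhere. This proves the bound (4.1) on a ball about $Rp$ of radius comparable to $R$. A finite covering, together with (F2) away from the cone, gives (4.1).

*Step 3: compactness.* Consider any solutions $\zeta_j$ of uniformly elliptic equations of the form (4.2) in $Q_{r_j}$, where $r_j\to\infty$ and the mean squares are bounded. Let $\bar\zeta_j(\xi)$ and $J_j(\xi)$ be the $g^2$-averages over $|\tau|<r_j/2$ of $\zeta_j$ and of $r_j\mathbf a_j\nabla\zeta_j$, taken at the horizontal point $r_j\xi$.

By Caccioppoli, $r_j\nabla\zeta_j$ is bounded in mean square on $Q_{r_j/2}$. So, along a subsequence, $\bar\zeta_j\to\bar\zeta$ weakly in $H^1(B_{1/2})$ and strongly in $L^2$, and $J_j\rightharpoonup J=(J',J_n)$ in $L^2$. By (4.3), $\zeta_j$ differs from its average by $o(1)$ in mean square.

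Let $\chi$ be a cutoff equal to $1$ near $0$, and let $\phi\in C_c^\infty(B_{1/2})$. Test the equation with $\phi(\xi/r_j)\chi(\tau/r_j)$ and with $\tau\phi(\xi/r_j)\chi(\tau/r_j)$. The terms containing $\chi'$ are exponentially small. In the limit,
$$\operatorname{div}J'=0,\qquad J_n=0.\tag{4.4}$$

*Step 4: equicontinuity.* If $\mathbf a_j\to I$ uniformly in Step 3, then $\bar\zeta$ is harmonic. Arguing by contradiction, we obtain constants $\theta,\delta_0,r_0$ with the following property. If $|\mathbf a-I|\le\delta_0$ and $r\ge r_0$, then the root-mean-square oscillation of a solution on $Q_{\theta r}$ is at most $\theta^{1/2}$ times its root-mean-square oscillation on $Q_r$.

Iterate this for our $\zeta$, about each point $(\xi,0)$ with $|\xi|\le\rho R/2$, from scale $\rho R/4$ down to scale $r_0$. At that scale use the local boundedness estimate for (4.2). For $r_0\le r\le\rho R/4$ we obtain
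$$\Big|\zeta(\xi,0)-\operatorname*{mean}_{(\xi,0)+Q_r}\zeta\Big|\le CN(r/R)^{1/2}.$$
Hence the traces $\zeta(\cdot,0)/N$, after rescaling, converge locally uniformly to the limit $\bar\zeta$ of Step 3.

*Step 5: the limit equation.* Let $P(\xi)$ be the gradient of the function whose graph is $\mathcal C$ near $p$. By Lemma 4.1,
$$\mathbf a(R\xi,\tau)\to\mathbf a_0(\xi):=D^2\mathcal L\big(P,\sqrt{1+|P|^2}\big)$$
pointwise and boundedly. Thus $J=\mathbf a_0(\nabla\bar\zeta,\omega)$ for some $\omega\in L^2$.

The minimum of $\mathcal L(P,\cdot)$ is $\mathcal A(P)=\sqrt{1+|P|^2}$, attained at $q=\mathcal A(P)$. So the Schur complement of the last diagonal entry of $\mathbf a_0$ is $D^2\mathcal A(P)$. Eliminating $\omega$ from (4.4) gives
$$\operatorname{div}\big(D^2\mathcal A(P)\nabla\bar\zeta\big)=0 .$$
This is the linearized minimal surface equation, so $(\nu\cdot e_n)\bar\zeta$ is a Jacobi field. Finally, the $C^1$ convergence of both nodal sets gives $h-\tilde h=(\nu\cdot e_n+o(1))\,\zeta(\cdot,0)$ at corresponding points. $\square$

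We recall the homogeneous Jacobi fields. The link of $\mathcal C$ is a product of two $k$-spheres of radius $1/\sqrt2$. A product of spherical harmonics of degrees $(i,j)$ gives Jacobi fields of homogeneity $\gamma$, where
$$\gamma^2+(2k-1)\gamma+2k=2i(i+k-1)+2j(j+k-1).$$
For $(0,0)$ the roots are $-\alpha$ and $-\beta$. For $(1,0)$ and $(0,1)$ they are $0$ and $1-2k$. For $(1,1)$ they are $1$ and $-2k$. All other roots are greater than $1$ or less than $-2k$.

The fields of homogeneity $0$ and $1$ are exactly those induced by translations and rotations. By separation of variables, a Jacobi field on $\mathcal C\setminus\{0\}$ bounded by $C\max(|x|^{\gamma_1},|x|^{\gamma_2})$ contains only homogeneities in $[\gamma_1,\gamma_2]$.

## 5. Behaviour at infinity

Call a solution $u$ *centred* if $u\to\mathcal C$ at every sequence of scales and, near infinity, $\Gamma_u$ is the normal graph over $\mathcal C$ of a function $h_u=O(|x|^{-1/2})$.

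**Proposition 5.1.** Under the hypothesis of Theorem B, one of $\pm u(\cdot+x_0)$ is centred for some $x_0$. Every $U_c$ is centred.

*Proof.* By (F1) and (F3), the blow-downs of $u$ form a compact connected set of stationary integral cones. By Allard's theorem, those near a rotation of $\mathcal C$ have smooth multiplicity-one links close to its link. All Jacobi fields of that link come from rotations, so the implicit function theorem shows that nearby minimal links are rotations of it. By connectedness, every blow-down of $u$ is a rotation of $\mathcal C$ with multiplicity one.

For large dyadic $R$ define
$$e(R)=\min_{\mathcal K}\ \max\big\{\operatorname{dist}(x,\mathcal K):x\in\Gamma_u,\ R\le|x|\le4R\big\}.$$
The minimum is over cones $\mathcal K$ congruent to $\mathcal C$ with vertex in $\overline B_{R/2}$. Let $\mathcal K_R$ attain it. By (F3), $e(R)=o(R)$, and $R^{-1}\mathcal K_R$ and $R^{-1}\mathcal K_{2R}$ are close to the same rotation of $\mathcal C$.

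A nontrivial infinitesimal motion of the cone has a normal velocity that vanishes on no open subset. Therefore
$$|\text{difference of the vertices of }\mathcal K_R,\mathcal K_{2R}|+R\cdot(\text{distance of their links})\le C\big(e(R)+e(2R)\big).\tag{5.1}$$

We claim that $e(R)=O(R^{-1/2})$. Choose $\delta>0$ so that no homogeneity lies in $(1,1+\delta]$. For $\eta>0$, the quotient
$$\frac{e(R)}{R^{-1/2}+\eta R^{1+\delta}}$$
attains its maximum over large dyadic $R$. If the claim fails, then as $\eta\to0$ the maxima tend to infinity and are attained at radii $R_j\to\infty$. With $N_j=e(R_j)\ge R_j^{-1/2}$ we then have
$$e(\lambda R_j)\le N_j\max(\lambda^{-1/2},\lambda^{1+\delta})$$
for each dyadic $\lambda$ and all large $j$.

Summing (5.1) over dyadic scales shows that the height of $\Gamma_u$ over $\mathcal K_{R_j}$ at scale $\lambda R_j$ obeys the same bound, up to a constant independent of $\lambda$. Move $\mathcal K_{R_j}$ to $\mathcal C$ by an isometry and fix the sign. Apply Proposition 4.2 with $\tilde u_j=U_0$, whose nodal set is exactly $\mathcal C$. The normalized heights converge to a Jacobi field bounded by $C\max(|x|^{-1/2},|x|^{1+\delta})$.

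This field is induced by a translation and a rotation. Move $\mathcal K_{R_j}$ by the corresponding translation of size $O(N_j)$ and rotation of size $O(N_j/R_j)$. This gives
$$e(R_j)\le o(N_j)+O(N_j^2/R_j)=o(N_j),$$
a contradiction. The claim follows.

By (5.1), the vertices of $\mathcal K_R$ now converge at rate $R^{-1/2}$ and the links at rate $R^{-3/2}$. By hypothesis the limit cone is $x_0+\mathcal C$ for some $x_0$. This proves the first assertion. It applies to $U_c$ by (3.2), and invariance forces $x_0=0$. $\square$

Since $\alpha+\beta=n-3$, we can fix $\gamma$ with
$$\alpha<\frac{n-3}2<\gamma<\beta .$$

**Lemma 5.2.** Let $u,\tilde u$ be centred and put $D=h_u-h_{\tilde u}$. Then either $D=O(|x|^{-\gamma})$, or $D$ has a strict sign near infinity and $|D|=|x|^{-\alpha+o(1)}$.

*Proof.* Let $M(r)=\max_{|x|=r}|D|$ for $r\ge r_0$, and suppose $r^\gamma M(r)$ is unbounded. The function $\omega(\lambda)=\max(\lambda^{-\gamma},\lambda^{-1/4})$ is submultiplicative. Take any sequence $R_j\to\infty$, and let $r_j$ maximize
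$$r\longmapsto\frac{M(r)}{\omega(r/R_j)} .$$
The maximum exists because $M(r)=O(r^{-1/2})$. Since $r^\gamma M(r)$ is unbounded, $r_j\to\infty$.

Submultiplicativity gives $M(r)\le M(r_j)\,\omega(r/r_j)$ for all $r\ge r_0$. In particular $M(r_j)\ge r_j^{-n}$ for large $j$. By Proposition 4.2, $D(r_j\,\cdot)/M(r_j)$ subconverges to a Jacobi field bounded by $\omega(|x|)$, with maximum modulus $1$ on $|x|=1$. This field must be $\pm|x|^{-\alpha}$.

Next, $r_j/R_j\to1$. If $\lambda r_j\le R_j$ along a subsequence, for a fixed $\lambda>1$, then replacing $r_j$ by $\lambda r_j$ multiplies the maximized quotient by $\lambda^{\gamma-\alpha}+o(1)>1$. If $r_j\ge\lambda R_j$, then replacing $r_j$ by $r_j/\lambda$ multiplies it by $\lambda^{\alpha-1/4}+o(1)>1$. Both are impossible.

So every sequence $R_j\to\infty$ has a subsequence along which $D(R_j\,\cdot)/M(R_j)\to\pm|x|^{-\alpha}$ locally uniformly. Hence $D$ has no zeros near infinity, and has one sign there because the link is connected. Also $|D(x)|/M(|x|)\to1$ and $M(2R)/M(R)\to2^{-\alpha}$, which give the rate. $\square$

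**Proof of Theorem A(4).** Let $c_1<c_2$. Near infinity, $h_c$ is decreasing in $c$. By Lemma 5.2 it suffices to exclude $h_{c_1}-h_{c_2}=O(|x|^{-\gamma})$. Assume this bound holds.

Let $E_R=B_{3R}\setminus B_{R/2}$ and define
$$I_R(\phi)=R^{-3/2}\int_{E_R}\big(R^{-k}+\mathbf 1_{\{|z|>R/2\}}\big)\,\phi .$$
By (4.1), (F2) and $\gamma>k-\frac12$,
$$I_R(U_{c_2}-U_{c_1})\le CR^{k-\frac12-\gamma}\log R\longrightarrow0.\tag{5.2}$$

For $c'>c$, the quotient $(U_{c'}-U_c)/(c'-c)$ is positive, equals $1$ at the origin, and solves a linear equation with a bounded potential. By the Harnack inequality and elliptic estimates, these quotients are precompact in $C^2_{\rm loc}$. In particular $c\mapsto U_c(x)$ is Lipschitz.

Applying almost everywhere differentiability on a countable dense set of points, we see that $\phi_c=\partial_cU_c$ exists in $C^2_{\rm loc}$ for almost every $c$. It is a positive invariant solution of $\Delta\phi_c+f'(U_c)\phi_c=0$, and $U_{c_2}-U_{c_1}=\int_{c_1}^{c_2}\phi_c\,dc$. By (5.2) and Fatou's lemma, there is such a $c$ with
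$$\liminf_{R\to\infty,\ R\in\mathbb N}I_R(\phi_c)=0.\tag{5.3}$$

Write $\phi=\phi_c$. Proposition 2.2, after reflection if $c>0$, gives $\kappa>0$ such that
$$\int\phi^2|\nabla\eta|^2=Q_{U_c}(\eta\phi)\ge\kappa$$
for every radial Lipschitz cutoff $\eta$ equal to $1$ on $B_1$.

Let $\Phi_i=\|\phi\|_{L^2(B_{i+1}\setminus B_i)}$. Let $\eta$ decrease from $1$ to $0$ across the shells $R\le i<2R$, linearly on each shell, with drops proportional to $\Phi_i^{-2}$. This gives $\sum\Phi_i^{-2}\le\kappa^{-1}$. By Hölder's inequality,
$$\sum_{R\le i<2R}\Phi_i\ge\kappa^{1/2}R^{3/2}.$$

Tile the $(s,t)$-quadrant by unit squares, and let $V\subset\mathbb R^n$ be the invariant set over one square. By invariance and the Harnack inequality,
$$\|\phi\|_{L^2(V)}\le C|V|^{-1/2}\int_V\phi .$$
Each $V$ meets at most three shells and has $|V|\ge1/C$. If $V$ meets one of our shells and also meets $\{|z|\le R/2\}$, then $|V|\ge R^{2k}/C$. Summing gives $\sum\Phi_i\le CR^{3/2}I_R(\phi)$. Hence $I_R(\phi)\ge\kappa^{1/2}/C$, contradicting (5.3). $\square$

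## 6. Proof of Theorem B

The next lemma is the comparison theorem of Lee and Lee [LL] in our setting. We include a short different proof.

**Lemma 6.1.** If $u,v$ are centred and $\{u>0\}\subset\{v>0\}$, then $u\le v$.

*Proof.* By (F2) and (F3), every limit of translates of $u$ is a nonzero solution, and it is real analytic. Rellich's theorem then gives a constant $C$ such that
$$\int_Q\phi^2\le\frac12\int_Q|\nabla\phi|^2+C\int_Qu^2\phi^2\tag{6.1}$$
for all unit cubes $Q$ and all $\phi\in H^1(Q)$. Indeed, a normalized sequence violating (6.1) would converge to a nonzero function whose product with a nonzero analytic function vanishes.

Let $d=(u_+-v_+)_+$. On $\{d>0\}$ we have $u>v>0$ and $\Delta d=(u^2+uv+v^2-1)d$. Let $\eta$ be Lipschitz with compact support, and put $\phi=d\eta$ and $I=\int d^2|\nabla\eta|^2$. Testing the equation with $d\eta^2$ gives
$$\int\big(|\nabla\phi|^2-(1-v^2)\phi^2\big)+\int u^2\phi^2\le I .$$
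The first integral is nonnegative, because $\phi\in H^1_0(\{v>0\})$ and $v$ is a positive solution of $\Delta v+(1-v^2)v=0$ there. Hence
$$\int u^2\phi^2\le I,\qquad\int|\nabla\phi|^2\le\int\phi^2+I .$$
Summing (6.1) over cubes gives $\int d^2\eta^2\le C\int d^2|\nabla\eta|^2$. By approximation we may take $\eta=e^{-\delta|x|}$. For small $\delta$ this forces $d=0$. So $u\le v$ on $\{u>0\}$.

On the open set $\{v<0\}$ we have $u\le0$, and hence $u<0$ by the strong maximum principle and analyticity. The same argument applied to $(-v,-u)$ gives $u\le v$ on $\{v<0\}$. At all other points $u\le0\le v$. $\square$

The foliation allows us to drop the hypothesis on any compact set.

**Lemma 6.2.** Let $u$ be centred. If $h_u\ge h_c$ near infinity, then $u\le U_c$ in $\mathbb R^n$. If $h_u\le h_c$ near infinity, then $u\ge U_c$ in $\mathbb R^n$.

*Proof.* We prove the first statement; the second is symmetric. For some $R$ we have $\{u>0\}\setminus B_R\subset\{U_c>0\}$. For $c'$ near $1$ we have $U_{c'}>0$ on $\overline B_R$, so $u\le U_{c'}$ by Lemma 6.1. Let $c^*$ be the least $c'\ge c$ with $u\le U_{c'}$.

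Suppose $c^*>c$. Then $h_{c^*}<h_c\le h_u$ near infinity, so $u\not\equiv U_{c^*}$, and hence $u<U_{c^*}$. Thus $U_{c^*}>0$ on the compact set $\{u\ge0\}\cap\overline B_R$. By continuity of the family, $\{u>0\}\subset\{U_{c'}>0\}$ for some $c'\in(c,c^*)$. Lemma 6.1 then contradicts the choice of $c^*$. $\square$

**Proof of Theorem B.** By Proposition 5.1 we may assume that $u$ is centred. Put $c=u(0)$ and apply Lemma 5.2 to $u$ and $U_c$.

If $h_u-h_c$ has a sign near infinity, then $u$ and $U_c$ are ordered by Lemma 6.2. They agree at the origin, so $u=U_c$.

Otherwise $h_u-h_c=O(|x|^{-\gamma})$. Since $\gamma>\alpha$, Theorem A(4) shows that for all $c_-<c<c_+$,
$$h_{c_+}<h_u<h_{c_-}\quad\text{near infinity}.$$
By Lemma 6.2, $U_{c_-}\le u\le U_{c_+}$ in $\mathbb R^n$. Letting $c_\pm\to c$ gives $u=U_c$. $\square$
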